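\documentclass[a4paper,11pt,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[height=22.5cm,width=15.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thm1}{Theorem}
\newtheorem{cor1}{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Singularities of globalizable vector fields]{Nilpotent singularities of globalizable vector fields in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

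\begin{document}
\begin{abstract}
Let $X$ be a holomorphic vector field on a threefold and $p$ an isolated zero of $X$ with nilpotent, possibly vanishing, linear part. We show that if $X$ is globalizable in the sense of Palais, then near $p$ it is a perturbation of a quasi-homogeneous vector field with an isolated zero and with weights $(1,1,1)$, $(1,1,2)$ or $(1,2,3)$. The Milnor number is therefore $8$, $6$ or $4$. Without the assumption on the linear part, the Milnor number is unbounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a holomorphic vector field on a complex manifold $M$. It generates an infinitesimal action of $\C$. We call $X$ globalizable if $M$ is an open subset of a possibly non-Hausdorff manifold with a holomorphic $\C$-action inducing $X$. Complete vector fields and their restrictions to open sets are examples.

Palais proved that $X$ is globalizable if and only if it is univalent, i.e. its solutions are single-valued functions of time (\cite{Palais}). Bergner extended this to Lie supergroups: an infinitesimal action on a supermanifold is globalizable if and only if the underlying action is univalent and a holonomy vanishes (\cite{Bergner}; see also \cite{Tuynman}). These criteria do not say which vector fields are univalent. Near a zero the condition is restrictive, as the non-univalent field $z^3\pa_z$ shows. One would like to know which singularities a globalizable vector field can have.

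In dimension two, this was settled for isolated zeros with nilpotent linear part by Rebelo and Ghys--Rebelo, who use the term semicomplete for univalent (\cite{Rebelo}, \cite{GR}). Up to an invertible factor, such a germ is quasi-homogeneous with weights $(1,1)$, $(1,2)$ or $(2,3)$.

In dimension three, univalent quasi-homogeneous vector fields have been studied in depth, by Chazy for third order equations (\cite{Chazy}) and by Guillot for quadratic vector fields (\cite{Guillot1}, \cite{Guillot2}). For general germs, the basic question is that of Ghys: can the second jet vanish at an isolated zero? Rebelo and Reis showed that it cannot on a compact threefold whose automorphism group has dimension at least two (\cite{RR1}); see \cite{RR3} for a survey. One difficulty is that an isolated zero in dimension three need not lie on an invariant curve (\cite{GL}).

In this paper, we show that the quasi-homogeneous models govern all nilpotent singularities in dimension three. The main result is the following:

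\begin{thm1}\label{thm:main}
Let $X$ be a globalizable holomorphic vector field near $0\in\C^3$, with an isolated zero at $0$ whose linear part is nilpotent or zero. Then there are local coordinates and weights $w$, equal up to order to
$$(1,1,1),\qquad (1,1,2)\qquad\text{or}\qquad (1,2,3),$$
such that $X=X_w+(\text{terms of higher weight})$, where $X_w$ is quasi-homogeneous of degree one, is globalizable and has an isolated zero. The Milnor number of $X$ is $8$, $6$ or $4$, respectively. The first case occurs exactly if the linear part vanishes.
\end{thm1}

All three cases occur. Since a vanishing second jet would force a Milnor number of at least $27$, the theorem contains the answer to the question of Ghys in dimension three. It gives more: if the linear part vanishes, then the quadratic part is not only non-zero but vanishes nowhere outside the origin. Thus it belongs to the class studied in \cite{Guillot1} and \cite{Guillot2}.

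The assumption on the linear part cannot be dropped. For saddle-nodes with generic eigenvalues univalence is known to be very restrictive (\cite{Reis}), but there is no bound in general:

\begin{thm1}\label{thm:ex}
For every $k\geq1$ there is a globalizable vector field on the unit polydisc in $\C^3$ whose only zero has eigenvalues $0,1,-1$ and Milnor number $k+1$.
\end{thm1}

Theorem~\ref{thm:main} also gives a local obstruction for the actions considered in \cite{Bergner}.

\begin{cor1}\label{cor:super}
Let $\lambda:\mathfrak g\to\mathrm{Vec}(\mathcal M)$ be a globalizable infinitesimal action of a complex Lie supergroup on a complex supermanifold of dimension $3|n$, and let $Y\in\mathfrak g_0$. Then every isolated zero with nilpotent linear part of the vector field underlying $\lambda(Y)$ is as described in Theorem~\ref{thm:main}.
\end{cor1}

The proof computes the Milnor number as the degree of $X+sR$, where $R$ is a continuous vector field which is radial at every divisor of a resolution of $X$. The zeros of $X+sR$ detect solutions tending to the origin like a power of time. Univalence forces all of them to be visible in the principal part $X_w$, where B\'ezout's theorem bounds their contribution. We use the resolution theorem of McQuillan and Panazzolo (\cite{MP}). An index argument on a resolution was used by Brunella to find trajectories of real vector fields in dimension three (\cite{Brunella}). The formula $\prod(1+1/w_i)$ for the Milnor number is familiar from algebraic actions (\cite{AC}). We do not classify the principal parts or the admissible higher terms, and we prove nothing in dimension four or higher.

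The paper is organized as follows. Section~\ref{sec:not} fixes the notation. In \S\ref{sec:formal}, formal invariant curves are shown to be regular singular. The radial vector fields are constructed in \S\ref{sec:rad}, and the points of the resolution are analysed in \S\ref{sec:loc}. The degree is computed in \S\ref{sec:count}, and the results above are proved in \S\ref{sec:proof}.

\section{Notation}\label{sec:not}
We write $a\lesssim b$ if $|a|\leq C|b|$ for a constant $C$, and $a\asymp b$ if also $b\lesssim a$. The Milnor number of $X$ at $0$ is $\mu=\dim\mathcal O_0/(Xz_1,Xz_2,Xz_3)$. It equals the Poincar\'e--Hopf index.

\begin{defi}
An integral path of $X$ is a pair $(\gamma,t)$ of piecewise smooth paths on $[0,1]$, with values in $M$ and $\C$, such that $\gamma'=t'X(\gamma)$. The field $X$ is univalent if $t(0)=t(1)$ always implies $\gamma(0)=\gamma(1)$.
\end{defi}

By \cite{Palais}, Chapter III, Theorem X, this is equivalent to globalizability. Univalence passes to open subsets and to locally uniform limits.

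\begin{rmk}\label{rmk:liouville}
Let $X$ be univalent on an open subset of $\C^3$ and $(\gamma,t)$ an integral path with $t$ closed. Then the flow along $t$ is the identity near $\gamma(0)$. Hence the variational equation has trivial monodromy along $\gamma$, and $\int\dv X\,dt\in2\pi i\Z$ by Liouville's formula.
\end{rmk}

Positive rational weights $w=(w_1,w_2,w_3)$ for the coordinates $z_i$ are called admissible if every monomial of $Xz_i$ has weight at least $w_i+1$. The monomials of weight exactly $w_i+1$ form the principal part $X_w$. If the linear part is nilpotent, then $(3,4,5)$ is admissible in Jordan coordinates. We set
$$\delta_s(z)=(s^{w_i}z_i)_i,\qquad \rho(z)=\max_i|z_i|^{1/w_i},\qquad \beta(w)=\prod_i\Big(1+\frac1{w_i}\Big),$$
$$E_w=\sum_i w_iz_i\pa_{z_i},\qquad G=X_w+E_w,\qquad Z=\{z\in\C^3\mid G(z)=0\}.$$
Then $s^{-1}\delta_s^*X\to X_w$ as $s\to0^+$.

\begin{rmk}\label{rmk:bezout}
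We have $\mu\geq\beta(w)$, with equality if and only if $X_w$ has an isolated zero. Moreover, $Z$ has at most $\beta(w)$ isolated points. Both facts reduce to the usual statements for homogeneous degrees (\cite{Fulton}, \S12.3 and \S12.4) by substituting $z_i=\xi_i^{Nw_i}$, where $Nw_i\in\Z$.
\end{rmk}

\begin{lemma}\label{lem:Z}
Let $X$ be univalent and $w$ admissible. Then $X_w$ is univalent on $\C^3$, and for $a\in Z$ the following holds:
\begin{enumerate}[(i)]
\item If $a_i\neq0$, then $w_i\in\Z$.
\item The set $Z$ is smooth at $a$, and $dG(a)$ is diagonalizable with kernel $T_aZ$. If all weights are integers, then so are its eigenvalues.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $X_w$ is a limit of univalent fields. If $x(\tau)$ is a solution of $G$, then $\big((e^{-w_j\tau}x_j(\tau))_j,e^\tau\big)$ is an integral path of $X_w$. So for $x(0)$ near $a$ we get $x_j(2\pi i)=e^{2\pi iw_j}x_j(0)$. Taking $x(0)=a$ gives (i). Furthermore the flow of $G$ is periodic near $a$, so it is linearized by averaging. This gives (ii).
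\end{proof}

In \S\ref{sec:formal}--\S\ref{sec:count}, $X$ is a univalent vector field near $0\in\C^3$ with an isolated zero and nilpotent linear part, and $w$ is admissible.

\section{Formal separatrices}\label{sec:formal}
A formal separatrix is a non-zero $\hat\gamma\in u\C[[u]]^3$ with $X(\hat\gamma)=g\hat\gamma'$ for some $g\in\C[[u]]$. It is a separatrix if it converges. As the zero is isolated, $g\neq0$. Put $\nu=\min_i\ord(\hat\gamma_i)/w_i$. A component attaining the minimum shows that $k=\ord g-1$ satisfies $k\geq\nu>0$. After a change of the parameter $u$, the time $t=\int du/g$ is
$$t=u^{-k}+c\log u,\qquad c\in\C.$$

\begin{lemma}[cf. \cite{Rebelo}]\label{lem:sep}
Every separatrix is parametrized by a solution $z(t)$ which is holomorphic at $t=\infty$ and vanishes there.
\end{lemma}

\begin{proof}
Choose the parametrization convergent and injective. The function $t$ takes equal values at pairs of points of the Riemann surface of $\log u$ whose arguments differ by about $2\pi/k$. By univalence, both points give the same $u$. Hence $k=1$ and $c=0$.
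\end{proof}

We use the following form of the Hukuhara--Turrittin theorem (see \cite{Sibuya}). After replacing $u$ by a root, a gauge transformation over $\C((u))$ brings the variational equation along $\hat\gamma$ to the form
$$u\,\frac{dv}{du}=(\Lambda(u)+C)v,$$
where $\Lambda$ is diagonal with entries in $u^{-1}\C[u^{-1}]$ and $C$ is a constant matrix commuting with $\Lambda$. The degree of $\Lambda$ is at most the pole order of the equation in any frame. Equality holds if the leading coefficient in that frame is not nilpotent. For a convergent equation whose exponential parts have degree at most $\alpha$ in $t$, the formal solutions are asymptotic to true solutions on any closed sector of opening less than $\pi/\alpha$.

We call $\hat\gamma$ irregular if $\Lambda\neq0$. In particular, $\hat\gamma$ is irregular if in some frame the variational equation reads
\begin{equation}\label{eq:irr}
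\frac{dv}{dt}=a\,(L+o(1))\,v,\qquad L\text{ constant and not nilpotent},\quad ta\to\infty.
\end{equation}

\begin{prop}\label{prop:formal}
No formal separatrix of $X$ is irregular.
\end{prop}

\begin{proof}
Suppose that $\Lambda\neq0$. The proof has three steps.

(1) \emph{At most two entries of $\Lambda$ are non-zero, and their degrees are less than $k$.} The series $X(\hat\gamma)$ is a non-zero Laurent solution of the variational equation, so one entry vanishes. In the frame $\mathrm{diag}(u^{\nu w_i})$ the matrix $dX(\hat\gamma)$ is $O(u^\nu)$. Thus the degrees are at most $k-\nu$.

(2) \emph{There is a solution close to $\hat\gamma$ on a sector of opening greater than $2\pi$ in $t$.} Put $\zeta=-k\log u=\sigma+i\theta$. Let $P$ be a truncation of high order of the gauge transformation and $\gamma_N$ the $N$-jet of $\hat\gamma$. The substitution $z=\gamma_N+Pv$ turns $dz/dt=X(z)$ into
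$$\frac{dv}{d\zeta}=\mathrm{diag}(\lambda_1,\lambda_2,\lambda_3)v+B(\zeta)v+f(\zeta)+Q(\zeta,v).$$
Each $\lambda_j$ is zero or of the form $c_je^{\alpha_j\zeta}(1+o(1))$ with $0<\alpha_j<1$. There is a constant $C_0$, independent of $N$, such that for large $N$ and $\sigma$
$$|B|\leq C_0,\qquad f\lesssim e^{(C_0-N/k)\sigma},\qquad Q(\zeta,0)=0,\qquad \pa_vQ\lesssim e^{C_0\sigma}|v|\quad\text{for }|v|\leq e^{-C_0\sigma}.$$

The set of real $\theta$ with $\re(c_je^{i\alpha_j\theta})\geq0$ consists of closed intervals of length $\pi/\alpha_j$, separated by open gaps of the same length. An interval for the smaller $\alpha_j$ does not fit into a gap for the larger one. So the at most two sets have a common point, which we take to be $\theta=0$. Choose a small $\kappa>0$ with $\alpha_j(\pi+2\kappa)<\pi$, and $\theta_j\in(-\kappa,\kappa)$ with $\re(c_je^{i\alpha_j\theta_j})>0$. Let
$$\Omega=\{\,|\theta|<\pi+\kappa,\ \ \sigma>\sigma_0+A\max(|\theta|-\kappa,0)\,\}.$$
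Consider the direction field $d_j=e^{-i\alpha_j(\theta-\theta_j)}$ if $\lambda_j\neq0$, and $d_j=1$ otherwise. In the first case its trajectories are parallel rays in the variable $e^{\alpha_j\zeta}$, along which $\theta$ moves monotonically towards $\theta_j$. We have $\re d_j>0$ for $|\theta|\leq\kappa$, and $|\im d_j|$ is bounded below for $|\theta|\geq\kappa$. Hence, for large $A$, forward trajectories stay in $\Omega$. Along them $\sigma\to\infty$ and $\re(\lambda_jd_j)\geq c'e^{\alpha_j\sigma_0}$ with $c'>0$.

Define, integrating along the trajectory from $\zeta$,
$$(T_j\phi)(\zeta)=-\int_\zeta^\infty\exp\Big(-\int_\zeta^{\zeta'}\lambda_j\Big)\phi(\zeta')\,d\zeta'.$$
Consider the holomorphic functions on $\Omega$ with finite norm $\sup e^{L\sigma}|\phi|$. By Cauchy's theorem, $T_j$ is a right inverse of $d/d\zeta-\lambda_j$ on this space. Its norm is at most $1/L$ if $\sigma_0$ is large. Choose $L>2C_0+1$, then $N$ large, then $\sigma_0$ large. The map $v\mapsto T(Bv+f+Q)$, $T=\mathrm{diag}(T_j)$, is then a contraction of the unit ball. Its fixed point gives a solution $z$ which agrees with $\hat\gamma$ to an order that tends to infinity with $L$. Since $t=e^\zeta+O(\zeta)$, this solution is defined for $|t|$ large and $|\arg t|<\pi+\kappa/2$.

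(3) By univalence, $z(t)$ is single-valued. It tends to $0$, so it is holomorphic at $t=\infty$. Its expansion in $u$ has no logarithm to high order, which forces $c=0$. For large $L$, the variational equation along $z(t)$ is therefore again irregular, with exponential parts of the same maximal degree $\alpha<1$ in $t$. Its solutions grow at most like $\exp(C|t|^\alpha)$, and they are single-valued by Remark~\ref{rmk:liouville}.

An exponential part of degree $\alpha$ decays on a closed sector of opening greater than $\pi$ and less than $\min(2\pi,\pi/\alpha)$. Thus some non-zero solution decays there faster than any power of $t$. The complementary sector has opening less than $\pi$, so the solution is bounded on it by the Phragm\'en--Lindel\"of principle. It is then holomorphic and flat at $\infty$, hence zero. This is a contradiction.
\end{proof}

\section{Charts and radial vector fields}\label{sec:rad}

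\begin{defi}
A chart is a holomorphic map $\Pi$ from a neighbourhood of $0\in\C^3$, with coordinates $x_1,x_2,x_3$, to the domain of $X$ such that:
\begin{enumerate}[(i)]
\item $\Pi^{-1}(0)$ is the divisor $H=\{x_1\cdots x_r=0\}$ for some $r\geq1$, and $\rho\circ\Pi\asymp x^e$ for some $e\in\Q_{>0}^r$;
\item outside $H$, the map $\Pi$ is locally biholomorphic with fibres of bounded cardinality.
\end{enumerate}
A family of charts is a covering if, for any choice of a neighbourhood of the origin in each chart, the images of finitely many of them contain a neighbourhood of $0$.
\end{defi}

The logarithmic frame of a chart is $D_i=x_i\pa_{x_i}$ for $i\leq r$ and $D_i=\pa_{x_i}$ for $i>r$. A field $V=\sum b_iD_i$ with holomorphic $b_i$ is called logarithmic. We write $\rho$ for $\rho\circ\Pi$.

\begin{thm}[\cite{MP}, based on \cite{Panazzolo}; see also \cite{RR2}]\label{thm:MP}
Consider a holomorphic foliation by curves and a normal crossings divisor on a complex threefold. Call a point elementary if a local generator of the vector fields tangent to both is non-zero there or has non-nilpotent linear part. Locally on the threefold there is a finite composition of weighted blow-ups of smooth orbifolds, with centres over the non-elementary points, after which the total divisor has normal crossings and all points of all orbifold charts are elementary.
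\end{thm}

First principalize the ideal $(z_i^{N/w_i})_i$ by Hironaka's theorem, then apply Theorem~\ref{thm:MP}, and centre a chart at each point of the compact fibre over $0$. We obtain a covering by charts in which
\begin{equation}\label{eq:chart}
\Pi^*X=x^mV,\qquad m\in\Z^r,\qquad V=\sum b_iD_i,
\end{equation}
and $V$ is non-zero at the origin or has non-nilpotent linear part.

For a function $f$ put $\ell(f)=\log|f|/\log\rho$, with the convention $\ell(f)f=0$ where $f=0$.

\begin{lemma}\label{lem:radial}
Let finitely many triples $(\Pi,K,f)$ be given, where $\Pi$ is a chart or the identity, $K$ is a compact subset of its domain and $f$ is holomorphic near $K$. For every $M$ there are a constant $C$ and a continuous vector field $R$ on a punctured neighbourhood of $0$ such that, for each triple,
\begin{equation}\label{eq:radial}
|(\Pi^*R)f-\ell(f)f|\leq\frac{C|f|}{|\log\rho|}+\rho^M\qquad\text{on }K\setminus\Pi^{-1}(0).
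\end{equation}
\end{lemma}

\begin{proof}
We first find a suitable vector at a single point $z\neq0$. List all preimages $q_1,\dots,q_l$ of $z$ in all the sets $K$, with the corresponding maps $\Pi_1,\dots,\Pi_l$. Since $l$ is bounded, only finitely many lists of maps occur. For each list, the tuples $(q_1,\dots,q_l)$ lie in a compact subset of the analytic set $\{\Pi_1(q_1)=\dots=\Pi_l(q_l)\}$.

By Hironaka's theorem, this compact set is covered by the images of finitely many closed polydiscs, under holomorphic maps into the analytic set, on which each of the given functions is zero or a unit times a monomial. If $u_j$ are the coordinates of such a polydisc, then $v=\sum u_j\log|u_j|\,\pa_{u_j}$ satisfies
$$|vf-f\log|f||\leq C|f|$$
with a uniform constant. Push $v$ forward to $z$ and divide by $\log\rho(z)$. The resulting vector satisfies \eqref{eq:radial} at all preimages of $z$, with strict inequality.

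By compactness of the sets $K$, the same constant vector works near $z$. The inequalities are convex in the vector, so a partition of unity gives $R$.
\end{proof}

\section{The points of the resolution}\label{sec:loc}

\begin{defi}\label{def:inert}
A sequence of points outside $H$ tending to the origin of a chart is radial of level $M$ if at these points $\Pi^*X=sv$, for numbers $|s|\leq\rho$ and vectors $v$ with
$$\frac{vx_i}{x_i}=\ell(x_i)+o(1)\quad(i\leq r),\qquad |vx_i|\leq(M+2)|x_i|+2\rho^M\quad(i>r).$$
The chart is inert if, for some $M\geq1$, there is no such sequence. It is periodic if
$$\Pi^*X=(\text{unit})\cdot x^m\sum_{i=1}^3k_ix_i\pa_{x_i},\qquad k_i\in\Q,\quad k_i\geq0\text{ for }i\leq r,\quad m\cdot k=1.$$
\end{defi}

Here and below, scalar products run over $i\leq r$. Along a radial sequence we have $\ell(x_i)\geq0$ and $\sum e_i\ell(x_i)\to1$. After passing to a subsequence, the coefficients of $v$ in the logarithmic frame therefore tend to
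\begin{equation}\label{eq:limit}
(\ell_1,\dots,\ell_r,0,\dots,0),\qquad\ell_i\geq0,\quad e\cdot\ell=1.
\end{equation}
The aim of this section is the following statement.

\begin{prop}\label{prop:cover}
There is a covering by charts each of which is inert or periodic.
\end{prop}

We start with a chart as in \eqref{eq:chart} and distinguish whether $b(0)=(b_i(0))_i$ vanishes.

\subsection{Points with $b(0)\neq0$}

\begin{lemma}\label{lem:A}
If $b(0)\neq0$, then the chart is inert, or it is periodic in suitable coordinates.
\end{lemma}

\begin{proof}
Suppose that there is a radial sequence. Then $b(0)$ is a multiple of \eqref{eq:limit} and $x^m\asymp s$. From $|s|\leq\rho$ we get $m\cdot\ell\geq1$. Dividing $V$ by a constant, we may assume $b(0)=(k_1,\dots,k_r,0,\dots,0)$ with $k_i\geq0$ and $m\cdot k=1$.

Let $\psi_\tau$ be the flow of $V$. For $x\notin H$, the time of $X$ along $\psi_\tau(x)$ is a constant multiple of $x^{-m}F(\tau,x)$, where
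$$F(\tau,x)=\int_0^\tau\exp\Big(-\int_0^{\tau'}(m\cdot b)(\psi_{\tau''}(x))\,d\tau''\Big)d\tau'.$$
This function is holomorphic and $F(\tau,0)=1-e^{-\tau}$. So there is a holomorphic germ $T$ with $T(0)=2\pi i$ and $F(T(x),x)=0$. By univalence, the local biholomorphism $h(x)=\psi_{T(x)}(x)$ satisfies $\Pi\circ h=\Pi$. The fibres of $\Pi$ outside $H$ have bounded cardinality, hence $h^l=\mathrm{id}$ for some $l\geq1$.

Write $h^l(x)=\psi_{T_l(x)}(x)$, with $T_l$ holomorphic and $T_l(0)=2\pi il$. The periods of a non-constant orbit are discrete, so $T_l$ is a first integral of $V$. Thus the flow of $W=(T_l/2\pi il)V$ has period $2\pi il$. Averaging along it linearizes $W$ with rational eigenvalues. For $i\leq r$, the average of $e^{-k_i\tau}x_i$ along this flow is $x_i$ times a unit. Hence the new coordinates again define a chart, and it is periodic.
\end{proof}

\subsection{Points with $b(0)=0$}
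The next lemma excludes a fast direction transverse to a slow radial motion.

\begin{lemma}\label{lem:loop}
Let $\Pi$ be a holomorphic germ with $\Pi(0)=0$, in coordinates $(x_1,x_2,y)$, which is locally biholomorphic outside $\{x_1\cdots x_r=0\}$, where $r\leq2$. It is impossible that
$$\Pi^*X=Ux^m\Big(-x^n\sum_{j=1}^2\big(k_j+O(|x|+|y|)\big)D_j+\big(\lambda y+O(|x|+|y|^2)\big)\pa_y\Big)$$
and $(\dv X)\circ\Pi=Ux^m(\lambda+o(1))$, where $U$ is a unit, $\lambda\neq0$, $0\neq n\in\Z_{\geq0}^r$, $k_j\geq0$, $k_j=0$ for $j>r$, and $m\cdot k>0$.
\end{lemma}

\begin{proof}
Rescale so that $(m+n)\cdot k=1$, and put $\alpha=n\cdot k\in[0,1)$. Let $\zeta$ be the time of $W=\Pi^*X/(Ux^{m+n})$, and let $F(\zeta)=\int_0^\zeta e^{\alpha\zeta'}d\zeta'$. As $\alpha<1$, there are paths $P_\pm$ from $1$ to $\pm\pi i$ which $F$ maps to straight segments. The real part of $F(\pm\pi i)-F(1)$ is negative. Fix $\varphi\in(0,\pi/2)$ so small that this remains true after multiplication by $e^{i\varphi}$.

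Solve $W$ along $P_\pm$, starting at $\zeta=1$ with $x_j=\varepsilon e^{i\vartheta_j-k_j}$ for $j\leq r$ and the other coordinates zero. Since $n\neq0$, the angles $\vartheta_j$ can be chosen so that $A=\lambda\prod_j(\varepsilon e^{i\vartheta_j})^{-n_j}$ has argument $\varphi$. Let $\varepsilon\to0$. As long as $|x|+|y|\leq\sqrt\varepsilon$, we have
$$x_j=\varepsilon e^{i\vartheta_j-k_j\zeta}(1+o(1))\quad(j\leq r),\qquad dy=A(1+o(1))\big(y+O(|x|+|y|^2)\big)\,dF.$$
Along the paths $\re(A\,dF)\leq-c|A\,dF|$ with $c>0$. So $|y|$ decreases whenever it exceeds a fixed multiple of $|x|$. Gronwall's inequality, applied to $x_2$ if $r=1$, now gives $|x|+|y|=O(\varepsilon)$, and the solution exists along both paths. The same estimates hold if the end of $P_+$ is replaced by segments from a fixed point of $P_+$ near $\pi i$ to the points of a small disc around $\pi i$. The solution is therefore holomorphic on this disc.

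The time of $X$ satisfies $dt=T_\varepsilon e^\zeta(1+o(1))d\zeta$ for a constant $T_\varepsilon\neq0$. On the disc we get
$$t(\zeta)-t(-\pi i)=T_\varepsilon(e^\zeta+1+o(1)).$$
By Rouch\'e's theorem this function has a zero $\zeta_\varepsilon\to\pi i$. The path from $-\pi i$ through $1$ to $\zeta_\varepsilon$ thus gives an integral path with closed time. Along it
$$\int\dv X\,dt=\int\lambda x^{-n}(1+o(1))\,d\zeta=A\big(F(\pi i)-F(-\pi i)+o(1)\big).$$
Now $F(\pi i)-F(-\pi i)$ is a positive multiple of $i$, namely $2i\sin(\pi\alpha)/\alpha$, or $2\pi i$ if $\alpha=0$. Since $\arg A=\varphi$, the integral has non-zero real part. This contradicts Remark~\ref{rmk:liouville}.
\end{proof}

\begin{lemma}\label{lem:B}
If $b(0)=0$, then the chart can be replaced in the covering by inert charts.
\end{lemma}

\begin{proof}
Here $V$ vanishes at the origin and has non-nilpotent linear part.

(1) \emph{Every formal curve through the origin which is invariant under $V$ lies in $H$.} Any other such curve projects to a formal separatrix. In the logarithmic frame, the variational equation along it has the matrix
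$$x^m(D_jb_i+m_jb_i)=x^m(L+o(1)),$$
where $m_j=0$ for $j>r$ and $L$ has the same non-zero eigenvalues as the linear part of $V$. Moreover $1/t\asymp\dot x_1/x_1=x^mb_1=o(x^m)$. So \eqref{eq:irr} holds, contrary to Proposition~\ref{prop:formal}.

We have $Vx_i\in\m^2$ for $i\leq r$. If $V$ had two non-zero eigenvalues, then $r=1$ and the formal centre manifold would be a curve transverse to $H$. Hence $V$ has exactly one non-zero eigenvalue $\lambda$. The Jacobian of $\Pi$ is a unit times a monomial and $b(0)=0$, so
\begin{equation}\label{eq:div}
(\dv X)\circ\Pi=x^m(\lambda+O(|x|)).
\end{equation}
As $\dv X(0)=0$, it follows that $m_i\geq1$ for all $i\leq r$.

(2) \emph{The centre manifold.} Choose coordinates $(\xi_1,\xi_2,\eta)$, with $\xi_i=x_i$ for $i\leq r$, in which the linear part of $V$ splits into a nilpotent block and $\lambda\eta\pa_\eta$. Write $V=a_1D_1+a_2D_2+(V\eta)\pa_\eta$. Subtract from $\eta$ the solution of $V\eta=0$. From now on let $\m$ be the maximal ideal of $\C\{\xi\}$, and let $J=(a_1(\xi,0),a_2(\xi,0))$. Hats denote formal completions. Then
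$$V\eta=U\eta+g(\xi),\qquad U(0)=\lambda,\quad g\in\m J.$$
The formal centre manifold $\eta=\hat\eta(\xi)$, $\hat\eta\in\hat\m^2$, satisfies $U\hat\eta+g=\sum a_i(\xi,\hat\eta)D_i\hat\eta$. This gives $\hat\eta\in\m\hat J$. By Nakayama's lemma, the coefficients $\hat a_i=a_i(\xi,\hat\eta)$ of the restricted field $\hat a=\sum\hat a_iD_i$ generate $\hat J$.

By (1), all invariant formal curves of $\hat a$, including curves of zeros, lie in $H$. By Seidenberg's theorem (\cite{Seidenberg}), there is a composition $\pi$ of $N\geq1$ point blow-ups after which the foliation of $\hat a$ has only simple singularities. The centres are zeros of the lifts of $\hat a$, so $\pi^*\hat a$ is logarithmic for the total divisor $H'$. Let $p\in\pi^{-1}(0)$. If $p$ is a simple singularity, its two transverse formal separatrices must be the components of $H'$. If $p$ is a regular point, its leaf is a component of $H'$, and any other component is transverse to it. In both cases, in coordinates $(x_1,x_2)$ at $p$ adapted to $H'$,
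$$\pi^*\hat a=h\,\omega,$$
where $h$ is a monomial supported in $H'$ and $\omega$ is logarithmic with coefficient vector $\omega(0)\neq0$. Each $\hat a_i$ is $\hat a\xi_i/\xi_i$ or $\hat a\xi_i$, so $h$ divides $\pi^*\hat J$. Let $\epsilon$ be a monomial generating $\pi^*\m$. By induction on $N$, the fields $\epsilon^N\pi^*D_i$ are logarithmic.

Choose a convergent $\eta_0$ with $\hat\eta-\eta_0\in\m^{N+1}\hat J$, and replace $\eta$ by $\eta-\eta_0$. Then $a_i(\xi,0)-\hat a_i$ and $(V\eta)(\xi,0)$ lie in $\m^{N+1}\hat J$. The coordinates $(x_1,x_2,\eta)$ define a chart $\Pi'$, in which
\begin{equation}\label{eq:slow}
V=h\sum_{j=1}^2\big(\omega_j(0)+O(|x|+|y|)\big)D_j+\big(U'\eta+O(h\epsilon^{N+1})\big)\pa_\eta,\qquad y=\frac{\eta}{h\epsilon^N},
\end{equation}
with $U'(0)=\lambda$. As $\pi$ is proper, the charts $\Pi'$ for all $p\in\pi^{-1}(0)$ can replace $\Pi$ in the covering.

(3) \emph{The chart $\Pi'$ is inert.} Take $M$ with $\rho^M\lesssim h\epsilon^{N+1}$, and suppose that there is a radial sequence of level $M$. Write $V=\tau v$ along it. The product $P=\xi_1\cdots\xi_r$ is a unit times a monomial which vanishes on every component of $H'$. By \eqref{eq:limit}, $vP/P$ has a positive limit, whereas $VP/P=\sum_{i\leq r}b_i\to0$. So $\tau\to0$. Now
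$$|V\eta|\leq|\tau|\big((M+2)|\eta|+2\rho^M\big)$$
and \eqref{eq:slow} give $\eta\lesssim h\epsilon^{N+1}$, hence $y\to0$. Comparing the first two components of $V=\tau v$, we see that $\omega(0)$ is a multiple of the first two entries of \eqref{eq:limit}, and that $h\asymp\tau$. In particular $h(0)=0$.

In the coordinates $(x_1,x_2,y)$ we then have $Vy=\lambda y+O(|x|+|y|^2)$. The old monomial $x^m$ vanishes on every component of $H'$. Together with \eqref{eq:div}, and after multiplying $V$ by a constant, this is the situation excluded by Lemma~\ref{lem:loop}.
\end{proof}

Lemmas~\ref{lem:A} and~\ref{lem:B} prove Proposition~\ref{prop:cover}.

\section{Computation of the Milnor number}\label{sec:count}
With separatrices parametrized as in Lemma~\ref{lem:sep}, consider the condition
\begin{equation}
z_i(t)=O(t^{-w_i})\quad\text{for all $i$ and every separatrix.}\tag{H}
\end{equation}

\begin{prop}\label{prop:count}
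Assume {\rm(H)} and one of the following:
\begin{enumerate}[(a)]
\item The set $Z$ is finite.
\item The weights are integers and $Z$ has at most $\beta(w)$ components. Each of them is a point, a curve, or a plane $\{\sigma=1\}$ with $\sigma$ linear and $X_w=-\sigma E_w$.
\end{enumerate}
Then $\mu=\beta(w)$ and $X_w$ has an isolated zero. In case {\rm(a)}, $Z$ has exactly $\beta(w)$ points.
\end{prop}

\begin{proof}
By Remark~\ref{rmk:bezout}, for the first assertion it suffices to show $\mu\leq\beta(w)$.

(1) \emph{Approximate first integrals.} In case (b), let $\Gamma$ be a component of $Z$ of positive dimension. We construct quasi-homogeneous rational functions $a_1,a_2,a_3$ of weight zero such that, near the points of $\Gamma$ outside a compact set, their denominators do not vanish, $a_i=z_i$ on $\Gamma$, and $Ga_i$ vanishes to second order on $\Gamma$.

For a plane take $a_i=z_i/\sigma^{w_i}$. For a curve, choose $j$ with $z_j\not\equiv0$ on $\Gamma$ and put $\sigma=-X_wz_j/(w_jz_j)$. This function has weight one and equals $1$ on $\Gamma$. The orbits of $E_w$ through $\Gamma$ fill a surface $S$, on which $X_w=-\sigma E_w$. So the derivation $\mathcal D=X_w/\sigma$ maps functions of weight zero to functions of weight zero vanishing on $S$. For a local equation $P$ of $S$ of weight zero, $\mathcal DP=\kappa P+O(P^2)$. Here $\kappa$ is an eigenvalue of $dG$ along $\Gamma$, with eigencovector $dP$. By Lemma~\ref{lem:Z}, $\kappa$ is a non-zero integer, since $dP$ annihilates $T\Gamma=\ker dG$. The functions
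$$a_i=(1-\kappa^{-1}\mathcal D)(z_i/\sigma^{w_i})$$
satisfy $\mathcal Da_i=O(P^2)$ and have the required properties.

(2) \emph{The field $R$.} Take the covering of Proposition~\ref{prop:cover}. By a diagonal argument, each inert chart has a neighbourhood of the origin and an $\varepsilon>0$ such that no point of this neighbourhood satisfies the conditions of Definition~\ref{def:inert} with $o(1)$ replaced by an error at most $\varepsilon$. Choose such neighbourhoods, and any small neighbourhoods in the periodic charts, and pass to a finite subcovering.

Apply Lemma~\ref{lem:radial}, with $M$ large, to the coordinates of these charts, to $z_1,z_2,z_3$, and to the numerators and denominators of the functions in (1). The field $R$ extends continuously by $R(0)=0$. In each chart, \eqref{eq:radial} gives
\begin{equation}\label{eq:fine}
\frac{Rx_i}{x_i}=\frac{\log|x_i|+O(1)}{\log\rho}\qquad(i\leq r).
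\end{equation}
For small $\rho$ it also gives the bound for $i>r$ in Definition~\ref{def:inert}, at the level $M'\leq M$ belonging to the chart. To see this, treat the cases $|x_i|\geq\rho^{M'+1}$ and $|x_i|<\rho^{M'+1}$ separately.

(3) \emph{There are $r_0,K>0$ such that every zero of $X+sR$ with $s>0$ and $\rho\leq r_0$ satisfies $\rho\leq Ks$.} Otherwise there is a sequence of zeros with $\rho\to0$ and $\rho/s\to\infty$. By (2), almost all of them avoid the inert neighbourhoods. So we may assume that they lie in one periodic chart.

There \eqref{eq:fine} gives numbers $c$ with $c\asymp x^m(\log\rho)/s$ and
$$ck_i=\log|x_i|+O(1)\qquad(i\leq r).$$
Hence $\im c=O(1)$, $\log|x^m|=\re c+O(1)$ and $\log\rho=(e\cdot k)\re c+O(1)$. In particular $c\asymp\log\rho$, so $x^m\asymp s$ and $\rho\asymp s^{e\cdot k}$.

On the other hand, take $x_i=\varepsilon e^{k_i\tau}$ for $i\leq r$, the other coordinates zero, and $\re\tau\to-\infty$. This curve projects to a separatrix along which $t\asymp x^{-m}$ and $\rho\asymp|t|^{-e\cdot k}$. So (H) gives $e\cdot k\geq1$. Thus $\rho\lesssim s$, a contradiction.

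(4) \emph{Rescaling.} For small $s$, the degree of $X+sR$ on $\{\rho=r_0\}$ is $\mu$. Let $B$ be a large Euclidean ball containing $\{\rho\leq K\}$ in its interior. By (3), the field
$$s^{-1}\delta_s^*(X+sR)=G+\eta_s$$
has degree $\mu$ on $\pa B$. By \eqref{eq:radial} for the functions $z_i$, we have $\eta_s\lesssim1/|\log s|$ on $B$.

In case (a), take $B$ containing $Z$ in its interior. The zeros of $G$ are non-degenerate by Lemma~\ref{lem:Z}. So $\mu=\#Z\leq\beta(w)$, which proves all assertions in this case.

(5) \emph{Case {\rm(b)}.} For a component $\Gamma$ as in (1), let $\psi=\sum|a_i|^2$. Near $\Gamma\cap\pa B$, the inequalities \eqref{eq:radial} for numerators and denominators and $E_wa_i=0$ give
$$\eta_s\psi=\frac{2}{\log(s\rho)}\sum_i|a_i|^2\big(\log|a_i|+O(1)\big)+O(s^\gamma)$$
for some $\gamma>0$. The term $O(1)$ is bounded independently of $B$. If $B$ is large and then $s$ is small, we get $\eta_s\psi\leq-c/|\log s|$ there, with $c>0$.

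For large $B$, the sphere $\pa B$ is transverse to $Z$. Choose a smooth field $\xi$ on $B$ which is tangent to $Z$, has only non-degenerate zeros on $Z$, and points inwards along $Z\cap\pa B$. Then $\xi\psi<0$ near $\Gamma\cap\pa B$. Join $G+\eta_s$ linearly to $G+\xi/|\log s|$. A zero of this homotopy on $\pa B$ would lie at distance $O(1/|\log s|)$ from some $\Gamma$, by Lemma~\ref{lem:Z}. At such a point $G\psi=O(1/|\log s|^2)$, while the perturbation contributes at most $-c'/|\log s|$ with $c'>0$. So there is no such zero.

Transversally to $Z$, the map $dG$ is complex linear and invertible. For small $s$, the zeros of $G+\xi/|\log s|$ therefore correspond to those of $\xi|_Z$, with the same indices. The Poincar\'e--Hopf theorem gives $\mu=\chi(Z\cap B)=\chi(Z)$. A point, a connected affine curve and a plane have Euler characteristic at most $1$. Hence $\mu\leq\beta(w)$.
\end{proof}

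\section{Globalizable singularities}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We distinguish cases by the rank of the linear part. In each case we find admissible weights which are either contradictory or satisfy the hypotheses of Proposition~\ref{prop:count}. The principal part is globalizable by Lemma~\ref{lem:Z}.

\medskip\noindent\textbf{Rank zero.}
The weights $(1,1,1)$ are admissible, and (H) holds by Lemma~\ref{lem:sep}. The set $Z$ is defined by three polynomials of degree at most two, so it has at most $8$ components. Suppose that it contains a surface $\{h=0\}$, where $h$ divides $G$. The origin is an isolated zero of $G$, so $h(0)\neq0$ and $G/h$ vanishes at $0$. This forces $G=(1-\sigma)E_w$ with $\sigma$ linear. Thus Proposition~\ref{prop:count}(b) applies and $\mu=8$.

\medskip\noindent\textbf{Rank two.}
There is a function $x$ such that $x$, $y=Xx$ and $u=X^2x$ are coordinates. Then
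$$X=y\pa_x+u\pa_y+f\pa_u,\qquad f=Ax^2+Bxy+Cx^3+\dots,$$
where the omitted terms have weight at least $4$ for the weights $(1,2,3)$. For weights $(p,p+1,p+2)$, the equations of $Z$ reduce to one polynomial in $x$ with non-zero linear term, so $Z$ is finite.

If $A\neq0$, the weights $(3,4,5)$ are admissible. At the point of $Z$ with $Ax=-60$, the characteristic polynomial of $dG$ is $(\lambda+1)(\lambda^2-13\lambda+60)$. This contradicts Lemma~\ref{lem:Z}(ii).

If $A=0$ and $B\neq0$, the weights $(2,3,4)$ are admissible. Suppose that a separatrix has $x=a/t+\dots$ with $a\neq0$. In the frame $(\delta x,t^{1/2}\delta y,t\,\delta u)$ its variational equation has the form \eqref{eq:irr}, with factor $t^{-1/2}$ and eigenvalues $0,\pm\sqrt{Ba}$. This is excluded by Proposition~\ref{prop:formal}, so (H) holds. But $X_w=y\pa_x+u\pa_y+Bxy\pa_u$ vanishes on the $x$-axis, contrary to Proposition~\ref{prop:count}.

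If $A=B=0$ and $C\neq0$, the weights $(\frac32,\frac52,\frac72)$ are admissible and $Z$ has a point with $x\neq0$. This contradicts Lemma~\ref{lem:Z}(i).

Hence $A=B=C=0$. The weights $(1,2,3)$ are admissible, and (H) holds by Lemma~\ref{lem:sep}. Proposition~\ref{prop:count} applies and $\mu=4$.

\medskip\noindent\textbf{Rank one.}
In suitable coordinates $X=y\pa_x+f\pa_y+g\pa_u$, where $f$ and $g$ vanish to second order. Let $q(x,u)$ be the quadratic part of $f(x,0,u)$. Replacing $x$ by $x+cu$ and $y$ by $X(x+cu)$, we may assume that $q$ is one of
$$0,\qquad q_0x^2+q_2u^2\ \ (q_0\neq0),\qquad q_1xu,\qquad q_2u^2.$$
Let $f_3$ be the coefficient of $u^3$ in $f$, and $g_0$ the coefficient of $x^2$ in $g$.

Write a separatrix as $(x,u)=(a,b)/t+O(t^{-2})$. Since $f=\ddot x=O(t^{-3})$, we have $q(a,b)=0$. In the frame $(\delta x,t^{1/2}\delta y,\delta u)$, the variational equation has the matrix $t^{-1/2}(L+o(1))$, where $L$ has eigenvalues $0$ and $\pm\sqrt{\pa_xq(a,b)}$. By Proposition~\ref{prop:formal},
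\begin{equation}\label{eq:q}
q(a,b)=\pa_xq(a,b)=0.
\end{equation}
The following table lists all cases, with admissible weights for $(x,y,u)$. The displayed coefficients of $q$ are non-zero.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l|l}
 &q&\text{condition}&w\\\hline
1&0& &(1,2,1)\\
2&q_0x^2&f_3=0&(2,3,1)\\
3&q_0x^2&f_3\neq0&(2,3,\frac43)\\
4&q_0x^2+q_2u^2& &(2,3,2)\\
5&q_1xu&g_0\neq0&(\frac32,\frac52,2)\\
6&q_2u^2&g_0\neq0&(\frac43,\frac73,\frac53)\\
7&q_1xu&g_0=0&(1,2,2)\\
8&q_2u^2&g_0=0&(1,2,\frac32)
\end{array}$$

In case 1, (H) holds by Lemma~\ref{lem:sep}. The set $Z$ lies in the plane $y=-x$, where it is defined by non-zero polynomials of degrees at most $3$ and $2$. So it has at most $6$ components, which are points or curves. Proposition~\ref{prop:count}(b) applies and $\mu=6$.

In case 2, \eqref{eq:q} gives $a=0$, so (H) holds. The equations of $Z$ are $y=-2x$, an equation $cu^2+u=0$, and a quadratic equation for $x$ with leading coefficient $q_0$. So $Z$ is finite, Proposition~\ref{prop:count} applies and $\mu=4$.

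In cases 3 and 4 we have $a=b=0$. In case 4 this follows from \eqref{eq:q}. In case 3, \eqref{eq:q} gives $a=0$, and then $O(t^{-4})=\ddot x=f_3b^3t^{-3}+O(t^{-4})$ gives $b=0$. So (H) holds. In both cases $X_wu=0$. Hence $Z$ lies in $\{u=0\}$ and is finite, while $X_w$ has a curve of zeros. This contradicts Proposition~\ref{prop:count}.

In cases 5 and 6, $X_w=y\pa_x+q\pa_y+g_0x^2\pa_u$, and $Z$ has a point with $x\neq0$. This contradicts Lemma~\ref{lem:Z}(i).

In cases 7 and 8, \eqref{eq:q} gives $b=0$, so (H) holds. In case 7, a point of $Z\setminus\{0\}$ has $y=-x\neq0$ and $q_1u=2+c_1x+c_2x^2$ for fixed constants $c_1,c_2$. The remaining equation is a polynomial in $x$ with constant term $4/q_1$. So $Z$ is finite and $\mu=\beta(w)=9/2$, which is absurd. In case 8, Lemma~\ref{lem:Z}(i) gives $u=0$ on $Z$. The remaining equation for $x$ has degree at most $3$ and a non-zero linear term. So $Z$ has at most $3$ points, whereas Proposition~\ref{prop:count} requires $\beta(w)=5$.

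Thus only cases 1 and 2 occur, and Theorem~\ref{thm:main} is proved.\qed

\subsection{Examples and supermanifolds}

\begin{ex}
The vector fields
$$x^2\pa_x+y^2\pa_y+u^2\pa_u,\qquad y\pa_x+2x^3\pa_y+u^2\pa_u,\qquad y\pa_x+6x^2\pa_y+u^2\pa_u$$
have only meromorphic solutions, so they are globalizable. Their Milnor numbers are $8$, $6$ and $4$. An example of rank two is given by the equation
$$x'''+4xx''+3(x')^2+6x^2x'+x^4=0,$$
whose solutions are the logarithmic derivatives of the polynomials of degree at most three.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
On the unit polydisc let
$$X=-x^{k+1}\pa_x+(y+kx^k)\pa_y+(-u+kx^k)\pa_u.$$
Its only zero is the origin, with the stated eigenvalues and Milnor number. On the invariant plane $x=0$ the field is linear, hence univalent. Along an integral path with $x\neq0$, we may normalize the time by $t=x^{-k}/k$. Then
$$d(e^{-t}y)=e^{-t}\,\frac{dt}t,\qquad d(e^tu)=e^t\,\frac{dt}t.$$
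Suppose that $t$ is closed, with base point $t_0$ and winding number $n$ around $0$. Then $y$ changes by $2\pi ine^{t_0}$ and $u$ changes by $2\pi ine^{-t_0}$. Both changes have modulus less than $2$, so $4\pi^2n^2<4$ and $n=0$. Hence $x$, $y$ and $u$ return to their initial values, and $X$ is univalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:super}]
A globalization of $\lambda$ has an underlying action of a complex Lie group on a possibly non-Hausdorff threefold containing $M$. Its restriction to the one-parameter group generated by $Y$ globalizes the vector field underlying $\lambda(Y)$. So Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
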